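\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\mc}{\mathcal}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator*{\Res}{Res}

\title{Bootstrap for Liouville theory with arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

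\begin{document}

\begin{abstract}
Guillarmou, Kupiainen, Rhodes and Vargas expressed the correlation functions of Liouville Conformal Field Theory on closed surfaces as integrals of DOZZ constants and conformal blocks over the spectrum. Their theorem requires each piece of the pants decomposition to satisfy a Seiberg bound of its own. We remove this hypothesis. In every genus and for every decomposition, we prove a bootstrap formula in the whole range where the path integral converges, and for its meromorphic continuation to all complex weights. The integral over the spectrum is completed by finitely many residue integrals of lower dimension, selected by a positivity rule. We then locate the poles: in every genus, a correlation function is an explicit product of Gamma and double Gamma functions times an entire function of the conformal weights.
\end{abstract}

\maketitle
\tableofcontents

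\section{Introduction}

According to the conformal bootstrap of Belavin, Polyakov and Zamolodchikov \cite{BPZ}, a two-dimensional Conformal Field Theory is determined by its spectrum and its three-point functions. For Liouville Conformal Field Theory (LCFT) this prediction has been proved in stages. The path integral was constructed in \cite{DKRV,DRV,GRV}. The DOZZ formula \cite{DO,ZZ} for the three-point function was proved in \cite{KRV}, and the Hamiltonian was diagonalised in \cite{GKRV1}. Guillarmou, Kupiainen, Rhodes and Vargas \cite{GKRV} then used Segal's axioms to reach all closed surfaces. Their formula covers only part of the weights for which the path integral makes sense. This paper treats all of them.

Fix $\gamma\in(0,2)$ and $\mu>0$, and put $b=\gamma/2$, $Q=b+b^{-1}$, $c_{\rm L}=1+6Q^2$. We write weights as $\alpha=Q-a$. The conformal weight is then $\Delta(a)=(Q^2-a^2)/4$ and the spectrum is the line $a\in i\R$. Consider a closed Riemannian surface of genus $\bg$ with $m\geq1$ marked points $y_i$. Set $N=2\bg-2+m$ and $L=3\bg-3+m$, and assume $N\geq 1$. The path integral defines
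\begin{equation}\label{seiberg}
G(a)=\Big\langle\prod_{i=1}^mV_{Q-a_i}(y_i)\Big\rangle\qquad\text{for}\quad a_i>0,\quad \sum_{i=1}^m a_i<NQ.
\end{equation}
These inequalities are the Seiberg bounds.

Let $\Lambda=b\N+b^{-1}\N$, where $0\in\N$, and let $\omega(k)$ be the number of pairs $(r,s)\in\N^2$ with $rb+s/b=k$. The double Gamma function $\Gamma_b$, normalised by $\Gamma_b(Q/2)=1$, has no zeros and has a pole of order $\omega(k)$ at $-k$. Put $\Upsilon(u)=1/(\Gamma_b(u)\Gamma_b(Q-u))$, $l(u)=\Gamma(u)/\Gamma(1-u)$ and $\hat\mu=\pi\mu\, l(b^2)b^{2-2b^2}$. The DOZZ constant with weights $Q-a_1,Q-a_2,Q-a_3$ is
\begin{equation}\label{dozz}
C(a)=\hat\mu^{-Q/\gamma}\Upsilon'(0)\prod_{i=1}^3\hat\mu^{a_i/\gamma}\Upsilon(a_i)\prod_{\eps\in\{\pm1\}^3}\Gamma_b\Big(\frac{Q+\eps\cdot a}{2}\Big).
\end{equation}

A decomposition of the surface into building blocks is encoded by a graph with $N$ trivalent vertices $v$, $L$ edges $e$ and $m$ legs. Attach $a_i$ to the legs and a variable $x_e$ to each edge. Write $z=(a,x)$, and let $z_v\in\C^3$ collect the variables at $v$, a loop being counted twice. In plumbing coordinates $\bq$, with $0<|q_e|\leq1$, the bootstrap integrand is
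\begin{equation}\label{integrand}
I(z)=\kappa\, e^{\sum_hc_h\Delta(z_h)}\rho(z)\prod_e|q_e|^{2\Delta(x_e)-\frac{c_{\rm L}}{12}}\;\mc F(z,\bq)\,\mc F^*(z,\bar\bq).
\end{equation}
Here $\kappa>0$ and $c_h\in\R$ are explicit constants depending on the metric. The factor $\rho$ is the product of the constants $C(z_v)$, with $x_e$ changed to $-x_e$ at one end of each edge. The series $\mc F$ is the normalised conformal block, and $\mc F^*$ is the series with conjugate coefficients, so that $\mc F\mc F^*=|\mc F|^2$ for real conformal weights. The main theorem of \cite{GKRV} (Theorems 1.1 and 8.4 there) reads
\begin{equation}\label{old}
G(a)=\int_{\R^L}I(a,i\xi)\,\dd\xi\qquad\text{provided that}\quad \sum_{i\text{ at }v}a_i<Q\ \text{ for every vertex }v.
\end{equation}

The condition in \eqref{old} is much stronger than \eqref{seiberg}. No decomposition satisfies it if some weight $\alpha_i$ is negative. None does on the sphere if all the weights equal $\gamma$ and $\gamma^2\leq4/3$. It is pointed out in \cite[Section 8.1]{GKRV}, after \cite{ZZ}, that additional terms should appear in such cases. We now describe these terms.

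The poles of the double Gamma functions in $\rho$ are indexed by $j=(v,\eps,r,s)\in\{\text{vertices}\}\times\{\pm1\}^3\times\N^2$. They are the zeros of the affine forms
\[\la_j(a,x)=Q+2rb+2s/b+\eps\cdot z_v=:\beta_j(a)+\ell_j\cdot x,\qquad \ell_j\in\Z^L.\]
Let $S$ be a set of indices whose vectors $\ell_j$ are linearly independent. There is a unique point
\[x_S=\sum_{j\in S}t_j\ell_j,\quad t_j\in\C,\qquad\text{such that}\quad\la_j(a,x_S)=0\ \text{ for all }j\in S.\]
We call $S$ \emph{active} if $\Re t_j>0$ for all $j\in S$. The empty set is active, with $x_\emptyset=0$. Let $S^\perp\subset\R^L$ be the orthogonal complement of $(\ell_j)_{j\in S}$, with its Euclidean measure, and put
\begin{equation}\label{IS}
\mc I_S(a)=\frac{(2\pi)^{|S|}}{\sqrt{\det(\ell_j\cdot\ell_{j'})_{j,j'\in S}}}\int_{S^\perp}\Big(I\prod_{j\in S}\la_j\Big)(a,x_S+i\xi)\,\dd\xi .
\end{equation}
We call $a$ \emph{non-resonant} if $\Re\la_j(a,x_S)\neq0$ for every active $S$ and every $j\notin S$. In that case no other pole meets these contours.

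Resonances are resolved by moving the poles slightly. Given a finite set $\mc J$ of indices and $\eta\in\R^{\mc J}$, replace $\la_j$ by $\la_j+\eta_j$ for $j\in\mc J$, and $I$ by $I\prod_{j\in\mc J}\la_j/(\la_j+\eta_j)$. We denote the resulting integrals \eqref{IS} by $\mc I^\eta_S$.

\begin{theorem}[\textbf{Conformal bootstrap for all weights}]\label{th:main}
Let $\gamma\in(0,2)$. The following holds in every genus, for every decomposition and all plumbing parameters.
\begin{enumerate}
\item The integrand $I$ is meromorphic on $\C^{m+L}$, with poles at most those of the factors $1/\la_j$. The correlation function $G$ extends meromorphically to $\C^m$. For each $a\in\C^m$ there are finitely many active sets.
\item If $a\in\C^m$ is non-resonant, the integrals \eqref{IS} converge absolutely for active $S$, and
\begin{equation}\label{new}
G(a)=\sum_{S\text{ \rm active}}\mc I_S(a).
\end{equation}
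\item For every $a\in\C^m$ outside a locally finite union of complex hyperplanes, and every large enough $\mc J$,
\[G(a)=\lim_{\eta\to0}\ \sum_{S\text{ \rm active for }(a,\eta)}\mc I^\eta_S(a).\]
The limit is taken over non-resonant $\eta$, which excludes finitely many hyperplanes of $\R^{\mc J}$ near $0$.
\end{enumerate}
\end{theorem}

On the exceptional hyperplanes in (3), $G$ is recovered by continuity wherever it is finite, in particular throughout \eqref{seiberg}. The hypothesis in \eqref{old} says that all $\beta_j(a)$ are positive. Only $S=\emptyset$ is then active, and \eqref{new} reduces to \eqref{old}.

For four points on the sphere, $\{j\}$ is active exactly when $\Re\beta_j<0$. If all $\alpha_i\in(0,Q)$, we obtain the discrete terms of \cite{ZZ}, at those intermediate weights $\alpha_1+\alpha_2+r\gamma$ and $\alpha_3+\alpha_4+r\gamma$ which are smaller than $Q$.

In general the new terms are not discrete. Take a torus cut into two annuli with one marked point each, and let $-\gamma/2<\alpha_1<0<\alpha_1+\alpha_2$ and $\alpha_2<Q$. Four singletons are active and they contribute equally. Four pairs are active and contribute nothing, since $\Upsilon(0)=0$. Hence
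\[G(a)=\int_{\R^2}I(a,i\xi)\,\dd\xi+8\pi\int_\R\big[(\alpha_1+x_1+x_2)I\big]\Big(a,-\frac{\alpha_1}2+ip,-\frac{\alpha_1}2-ip\Big)\dd p .\]

The individual terms in \eqref{new} have many poles that depend on the graph. Our second result shows that most of them cancel. What remains has the shape of the DOZZ formula.

\begin{theorem}[\textbf{Poles in every genus}]\label{th:poles}
There is an entire function $E$ on $\C^m$, depending on the marked surface, such that
\begin{equation}\label{factor}
G(a)=E\big(\Delta(a_1),\dots,\Delta(a_m)\big)\prod_{i=1}^m\frac{a_i\,(\pi\mu\, l(b^2))^{a_i/\gamma}}{\Gamma(1+ba_i)\Gamma(1+a_i/b)}\prod_{\eps\in\{\pm1\}^m}\Gamma_b\Big(\frac{NQ+\eps\cdot a}{2}\Big).
\end{equation}
Suppose moreover that $m\geq2$ or $\gamma^2\notin\Q$. Then for each $K\in\Lambda$ there is a surface of genus $\bg$ with $m$ marked points for which $G$ has a pole of order exactly $\omega(K)$ along $\sum_ia_i=NQ+2K$.
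\end{theorem}

Thus $G$ obeys the reflection relation of the DOZZ formula in each variable. Its only poles are the screening hyperplanes $\sum_i\alpha_i+Q(2\bg-2)=-r\gamma-4s/\gamma$, $r,s\in\N$, and their images under the reflections $\alpha_i\mapsto2Q-\alpha_i$. They are simple if $\gamma^2\notin\Q$.

\subsection{Overview of the proof}
We cut out discs around the marked points and pair the amplitude of the remaining surface with eigenstates of the Hamiltonian. For external weights on the spectrum, \eqref{old} then holds in every decomposition. The proof has three steps.

\noindent\textbf{Step 1.} The Hilbert--Schmidt property of the pants amplitude gives an integral bound on the spectrum for each term of $I$. A term of level $n$ is a fixed special function times a rational function of degree $O(n\log n)$. A harmonic measure estimate turns the integral bound into a pointwise bound at complex momenta, with a loss that is subexponential in $n$ and sub-Gaussian in the momenta (Section \ref{sec:blocks}).

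\noindent\textbf{Step 2.} Contours can now be moved. The sum in \eqref{new} does not jump when a pole crosses one of its contours, because another set becomes active at that moment (Section \ref{sec:contours}).

\noindent\textbf{Step 3.} Poles of $G$ come from pinched contours. All decompositions give the same function, so each hyperplane can be examined in the decomposition best suited to it. The torus with two points and the one-point functions need separate arguments (Section \ref{sec:poles}).

\subsection{Related works and future directions}
In physics, the screening poles go back to Goulian and Li \cite{GL} and guided the discovery of the DOZZ formula. Continuation of the bootstrap integral by deforming contours appears in \cite{ZZ,Te}, and pinched contours are used to study Liouville correlators in \cite{CEMR}. We follow this picture.

On the mathematical side, the closest results are \cite{GKRV} and the recent work of Baverez, Guillarmou, Kupiainen, Rhodes and Xie \cite{BGKRX}. The latter extends the blocks and the formula \eqref{old} to Teichm\"uller space, and keeps a Seiberg bound on each building block. The bootstrap for bordered surfaces is proved in \cite{GRW}. The continuation and reflection of single eigenstates are studied in \cite{BGKRV}, and leading fusion asymptotics on the sphere in \cite{BW}.

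Convergence of blocks away from the spectrum is only a tool here. For blocks on the sphere and the torus it has been obtained by other methods, see \cite{GRSS,GRSS2,ABT,LF}. Our Lemma \ref{lem:prop} is an argument of Bernstein--Walsh type. Integrating residues over affine subspaces centred at the point nearest to the origin is the device of Langlands' residue calculus, in the form given by Heckman and Opdam \cite{HO}.

We do not treat $\gamma=2$. For $m=1$ and $\gamma^2\in\Q$, formula \eqref{factor} holds, but we have not shown that the orders of its poles are attained.

\section{Background and notations}\label{sec:back}

This section collects the properties of special functions and the results of \cite{GKRV} that we use. The letter $\kappa$ denotes positive constants independent of the weights and of the Young diagrams. Products over $k\in\Lambda$ are taken with multiplicity $\omega(k)$.

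\subsection{Special functions and the Shapovalov form}
The shift equations of $\Gamma_b$ give
\begin{equation}\label{shift}
\hat\mu^{a/\gamma}\Upsilon(a)\Gamma_b(Q+a)\Gamma_b(Q-a)=2\pi\,\frac{a\,(\pi\mu\, l(b^2))^{a/\gamma}}{\Gamma(1+ba)\Gamma(1+a/b)}.
\end{equation}
The function $1/\Gamma_b$ is a Weierstrass product of genus two, and $\Lambda$ has $O(R^2)$ points in $[0,R]$. Hence, for $R\geq2$ and $|u|\leq R$,
\begin{equation}\label{weier}
\frac1{\Gamma_b(u)}=U_R(u)\prod_{k\in\Lambda,\,k\leq2R}(u+k),\qquad\big|\log|U_R(u)|\big|\leq CR^2\log R,
\end{equation}
with $U_R$ holomorphic. Since $|A+B|\geq|A|+|B|-1$ for finite non-empty sets of integers,
\begin{equation}\label{sumset}
\omega(k)+\omega(k')-1\leq\omega(k+k'),\qquad k,k'\in\Lambda .
\end{equation}

Let $F_n(x)$ be the Gram matrix at level $n$ of the Verma module with central charge $c_{\rm L}$ and highest weight $\Delta(x)$. It is indexed by the Young diagrams $\nu$ with $|\nu|=n$, whose number $p(n)$ is at most $e^{C\sqrt n}$. It is real and positive definite for $x\in i\R$. Put
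\[D_n(x)=\prod_{r,s\geq1,\ rs\leq n}\big(x^2-(rb+s/b)^2\big).\]
This polynomial has degree $O(n\log n)$, and $\Upsilon(x)/D_n(x)$ is entire.

\begin{lemma}\label{lem:kac}
The entries of $D_nF_n^{-1}$ are even polynomials of degree at most $\deg D_n$.
\end{lemma}
\begin{proof}
By the Kac formula \cite[Lecture 8]{KR}, $\det F_n$ is a non-zero numerical constant times $\prod_{rs\leq n}(\Delta-\Delta_{r,s})^{p(n-rs)}$, where $\Delta_{r,s}=\Delta(rb+s/b)$. If $b^2\notin\Q$, the $\Delta_{r,s}$ are distinct. At $\Delta_{r,s}$ there is a singular vector of level $rs$, whose descendants span a subspace of $\ker F_n$ of dimension $p(n-rs)$. The corank therefore equals the vanishing order of the determinant, and $F_n^{-1}$ has a simple pole. So $\det F_n$ divides $D_n\operatorname{adj}F_n$. The remainder of this division is continuous in $b$, hence it vanishes for all $b$.

Divide the row and the column of each $\nu$ by $\Delta^{s(\nu)/2}$, where $s(\nu)$ is the number of parts of $\nu$. The resulting matrix tends to a positive diagonal matrix as $\Delta\to+\infty$. Thus $F_n^{-1}$ is bounded at infinity.
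\end{proof}

\subsection{Amplitudes and spectral resolution}
A surface $\Sigma$ of \emph{type} $(\bg,m)$ is a connected admissible surface \cite[Section 3.1]{GKRV} of genus $\bg$, without marked points, with $m\geq1$ analytically parametrised incoming boundary circles. We always assume $N=2\bg-2+m\geq1$. Two incoming circles are glued through $e^{i\theta}\mapsto e^{-i\theta}$, and $\mathbf O$ is the induced involution of the Hilbert space $\mc H=L^2(\mu_0)$. We write $c$ for the zero mode of a boundary field. The following facts are proved in \cite{GKRV}, to which the numbers refer.

\smallskip
\noindent\textbf{(F1)} (Theorem 4.4.) The amplitude $\mc A_\Sigma$ satisfies $e^{\sum\beta_i|c_i|}\mc A_\Sigma\in\mc H^{\otimes m}$ whenever $\beta_i\geq0$ and $\sum\beta_i<NQ$.

\smallskip
\noindent\textbf{(F2)} (Propositions 4.7, 5.1, 5.2 and Lemma 7.6.) Up to a factor $\kappa$, gluing circles amounts to contracting amplitudes with the form $\int u\,\mathbf Ov\,\dd\mu_0$. A conformal change of the metric in the interior multiplies $\mc A_\Sigma$ by a positive constant. If one circle of a pair of pants is tested against an element of $\mc H$, the amplitude becomes the kernel of a product of two Hilbert--Schmidt operators, and self-gluing computes its trace.

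\smallskip
\noindent\textbf{(F3)} (Propositions 6.2, 6.4, 6.11 and Corollary 6.5.) The eigenstates $\Psi_{Q-x,\nu,\tilde\nu}$ are continuous in $x\in i\R$ with values in $e^{\beta|c|}\mc H$, for any $\beta>0$. Put $\hat u(x,\nu,\tilde\nu)=\int u\,\Psi_{Q-x,\nu,\tilde\nu}\,\dd\mu_0$. The map
\[\mc Uu(\xi)=(4\pi)^{-1/2}\big(F^{-1/2}(i\xi)\otimes F^{-1/2}(i\xi)\big)\hat u(i\xi),\qquad F=\textstyle\bigoplus_nF_n,\]
extends to an isometry from $\mc H$ into $L^2(\R;\ell^2)$, and
\[\int u\,\mathbf Ov\,\dd\mu_0=\int_\R\sum_{\nu,\tilde\nu}\mc Uu(\xi,\nu,\tilde\nu)\,\mc Uv(-\xi,\nu,\tilde\nu)\,\dd\xi.\]

\smallskip
\noindent\textbf{(F4)} (Proposition 6.2 and the proof of Corollary 11.5.) The primary state $\Psi_{Q-a}$ is holomorphic for $0<\Re a<\beta$, and continuous up to $\Re a=0$, with values in $e^{\beta|c|}\mc H$. For real $a>0$ it is $\kappa$ times the amplitude of the unit disc with a marked point of weight $Q-a$ at the origin.

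\smallskip
For $a\in i\R^m$ and Young diagrams $\bnu=(\nu_i)_i$, $\tilde\bnu=(\tilde\nu_i)_i$, define
\begin{equation}\label{Z}
Z_\Sigma(a,\bnu,\tilde\bnu)=\int\mc A_\Sigma\prod_{i=1}^m\Psi_{Q-a_i,\nu_i,\tilde\nu_i}\,\dd\mu_0^{\otimes m}.
\end{equation}

\noindent\textbf{(F5)} (Theorem 11.1 and Corollary 11.4.) For a pair of pants $\mc P$,
\[Z_{\mc P}(a,\bnu,\tilde\bnu)=\kappa\, e^{\sum c_i\Delta(a_i)}\,C(a)\,w_{\mc P}(\bnu)\,w^*_{\mc P}(\tilde\bnu).\]
Here $c_i\in\R$, $w_{\mc P}(\bnu)$ is a polynomial in the three weights $\Delta(a_i)$ with $w_{\mc P}(\emptyset)=1$, and $w_{\mc P}^*$ has the conjugate coefficients. Gluing an annulus of parameter $q$ to the $i$-th circle multiplies $Z_{\mc P}$ by $|q|^{2\Delta(a_i)-c_{\rm L}/12}q^{|\nu_i|}\bar q^{|\tilde\nu_i|}$.

\smallskip
The degree of $w_{\mc P}(\bnu)$ is at most $\sum|\nu_i|$. Indeed, it is obtained in \cite[Section 11.2]{GKRV} by applying one Ward identity to the three-point function for each part of each $\nu_i$. Every application contributes one conformal weight or one derivative in the positions, and so raises the degree by at most one.

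\section{Conformal blocks off the spectrum}\label{sec:blocks}

In this section we bound the bootstrap integrand in tubes around the spectrum, term by term in the level. The main result is Proposition \ref{prop:bound}.

\subsection{From integral bounds to pointwise bounds}
Fix a constant $A$, a polynomial $\mathfrak q$ of degree at most $2$ on $\C^d$, and two finite families $\mc L,\mc L'$ of real linear forms. For $n\in\N$, consider the functions
\begin{equation}\label{class}
f(z)=e^{\mathfrak q(z)}P(z)\prod_{\ell\in\mc L'}\frac{\Upsilon(\ell(z))}{D_{n_\ell}(\ell(z))}\prod_{\ell\in\mc L}\Gamma_b\Big(\frac{Q+\ell(z)}2\Big),
\end{equation}
where $n_\ell\leq n$ and $P$ is a polynomial of degree at most $A(n+1)\log(n+2)$. Given $T\geq0$, choose $k_T$ such that $|\ell(\sigma)|\leq k_T$ for all $\ell\in\mc L$ and all real $\sigma$ with $|\sigma|\leq T+1$. Put
\[\Pi_T(z)=\prod_{\ell\in\mc L}\ \prod_{k\in\Lambda,\,k\leq k_T}(Q+2k+\ell(z)).\]
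Then $\Pi_Tf$ is holomorphic for $|\Re z|\leq T+1$.

\begin{lemma}\label{lem:prop}
There is a constant $C$, independent of $n$, $n_\ell$ and $P$, such that for $|\Re z|\leq T$,
\[|\Pi_Tf(z)|\leq\|f\|_{L^1(i\R^d)}\exp\big(C(1+n+|z|^2)^{2/3}\big).\]
\end{lemma}
\begin{proof}
We may assume $\|f\|_{L^1}=1$. Fix $z_0$ with $|\Re z_0|\leq T$ and put $R=2+|z_0|+\sqrt n$. Let $B$ be the ball of radius $(T+3+d)R$ about the origin of $\C^d$. By \eqref{weier}, on $B$ we can write
\[f=\frac{U\,P_1}{\prod_{\ell\in\mc L}\prod_{k\leq CR}(Q+2k+\ell)},\qquad\deg P_1\leq CR^2\log R,\qquad\big|\log|U|\big|\leq CR^2\log^2R,\]
with $P_1$ a polynomial and $U$ holomorphic. Here each linear factor of $D_{n_\ell}$ either cancels a factor extracted from $\Upsilon$, or has modulus between $1$ and $CR^2$ on $B$ and is put into $U$. The integral of $|P_1|$ over $i[0,1]^d$ is at most $e^{CR^2\log^2R}$. Expanding $P_1$ in Legendre polynomials gives $\sup_B|P_1|\leq(CR)^{C(1+\deg P_1)}\|P_1\|_{L^1(i[0,1]^d)}$. Hence
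\begin{equation}\label{crude}
|UP_1|\leq e^{CR^2\log^2R}\quad\text{on }B.
\end{equation}

Let $z=\sigma+i\xi$ with $|z-z_0|\leq1$. Define $f_\sigma$ from $f$ by changing $\ell$ to $-\ell$ in each factor of the denominator for which $\ell(\sigma)<0$. Then $|f_\sigma|=|f|$ on $B\cap i\R^d$. All the new factors have real part at least $Q>1$ at the points $i\xi+t\sigma$ with $\Re t\geq0$. So $t\mapsto f_\sigma(i\xi+t\sigma)$ is holomorphic on the half-disc $\{\Re t\geq0,\ |t|\leq R\}$, and is bounded there by \eqref{crude}.

Seen from $t=1$, the arc of this half-disc has harmonic measure at most $C/R$. On the diameter, the harmonic measure has density at most $1/(\pi(1+\tau^2))$. Subharmonicity of $\log|f_\sigma|$ and Jensen's inequality give
\[|f_\sigma(z)|\leq e^{CR\log^2R}\Big(1+\int_\R|f(i\xi+i\tau\sigma)|\frac{\dd\tau}{\pi(1+\tau^2)}\Big).\]
For $k>k_T$ we have $|Q+2k-\ell(z)|\leq(1+C/k)|Q+2k+\ell(z)|$, and $\sum_{k_T<k\leq CR}1/k\leq CR$. Therefore $|\Pi_Tf(z)|\leq e^{CR}|f_\sigma(z)|$. We now integrate over the unit ball about $z_0$, first in $\xi$, and use $\|f\|_{L^1}=1$. The mean value inequality gives $|\Pi_Tf(z_0)|\leq e^{CR\log^2R}\leq e^{C'R^{4/3}}$.
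\end{proof}

\subsection{Bounds on the integrand}
Cut a surface $\Sigma$ along $L$ disjoint parametrised analytic curves into pairs of pants $\mc P_v$. By (F2), we may take the metric admissible along these curves. Fix the Young diagrams on the $m$ boundary circles. For $\bn=(n_e,\tilde n_e)_e\in\N^{2L}$, let $I_\bn(z)$ be the product $\kappa\prod_vZ_{\mc P_v}$, contracted along each edge with $F_{n_e}^{-1}(x_e)\otimes F_{\tilde n_e}^{-1}(x_e)$. The two ends of $e$ carry the variables $x_e$ and $-x_e$, and $\kappa$ collects the constants of (F2) and (F3).

By \eqref{dozz}, (F5) and Lemma \ref{lem:kac}, $I_\bn$ has the form \eqref{class} with $n=|\bn|$. The family $\mc L'$ consists of $a_i$, $x_e$ and $-x_e$, with indices $n_\ell$ equal to $0$, $n_e$ and $\tilde n_e$ respectively. The family $\mc L$ consists of the forms $\eps\cdot z_v$. Moreover,
\begin{equation}\label{J}
J_\bn(z):=I_\bn(z)\Big/\prod_{i=1}^m\hat\mu^{a_i/\gamma}\Upsilon(a_i)
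\end{equation}
is even in each of the variables $a_i$ and $x_e$.

\begin{proposition}\label{prop:bound}
There is $\delta>0$ such that, for every $T$,
\[|\Pi_TI_\bn(z)|\leq C_T\,e^{-\delta(|\bn|+|\Im z|^2)}\qquad\text{for }|\Re z|\leq T,\ \bn\in\N^{2L}.\]
The same bound holds for $J_\bn$ on $\{|a|\leq T,\ |\Re x|\leq T\}$.
\end{proposition}
\begin{proof}
Let $\mc P$ be a pair of pants and let $\bn\in\N^6$ be a choice of levels. For $z\in i\R^3$, let $h_{\mc P,\bn}(z)$ be the squared $\ell^2$ norm of the component of level $\bn$ of $(F^{-1/2})^{\otimes6}Z_{\mc P}(z)$. By (F5), it equals $\kappa\, e^{2\sum c_i\Delta(z_i)}C(z)C(-z)$ times two factors, each a contraction of $w_{\mc P}$ and $w^*_{\mc P}$ with three matrices $F^{-1}$. So it has the form \eqref{class}. By (F1) and (F3), its integral over $i\R^3$ is at most $(4\pi)^3\|\mc A_{\mc P}\|^2$. Lemma \ref{lem:prop} with $T=0$ gives
\[h_{\mc P,\bn}(z)\leq\exp\big(C(1+|\bn|+|z|^2)^{2/3}\big),\qquad z\in i\R^3.\]

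Now $\mc P$ is obtained from a slightly smaller pair of pants $\mc P'$ by attaching three flat cylinders of some length $\tau>0$. By (F5), $h_{\mc P,\bn}=\kappa\, e^{-2\tau|\bn|-\tau|z|^2}h_{\mc P',\bn}$. Applying the previous bound to $\mc P'$, we obtain $h_{\mc P,\bn}(z)\leq Ce^{-\tau(|\bn|+|z|^2)/2}$ on $i\R^3$.

For $z\in i\R^{m+L}$, write the contraction $I_\bn(z)$ in orthonormal bases. It has at most $e^{C\sqrt{|\bn|}}$ terms. Each is bounded by $\prod_vh_{\mc P_v}^{1/2}$ times a polynomial in $|a|$, which accounts for the norms of the fixed external descendants. Hence $|I_\bn(z)|\leq Ce^{-4\delta(|\bn|+|z|^2)}$ on $i\R^{m+L}$, for some $\delta>0$. The function $e^{-2\delta\sum z_h^2}I_\bn$ therefore has $L^1$ norm at most $Ce^{-4\delta|\bn|}$, and Lemma \ref{lem:prop} applied to it gives the claim.

Finally, $\Pi_TJ_\bn$ is holomorphic in the tube. Its bound follows from the maximum principle in each $a_i$, on a circle that avoids the zeros of $\Upsilon$.
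\end{proof}

In particular $I=\sum_\bn I_\bn$ and $J=\sum_\bn J_\bn$ are meromorphic, with poles at most those of the factors $1/\la_j$. With empty external diagrams, and with the plumbing annuli absorbed into the pants by (F5), this $I$ has the form \eqref{integrand}. Keeping only the terms with $\tilde n_e=0$, and dividing by a fixed holomorphic function, shows that the series $\prod_e\Upsilon(x_e)\,\mc F(z,\bq)$ converges locally uniformly on $\C^{m+L}$.

\subsection{The bootstrap on the spectrum}
\begin{proposition}\label{prop:spec}
For $a\in i\R^m$, all external diagrams and every decomposition, $Z_\Sigma(a)=\int_{\R^L}I(a,i\xi)\,\dd\xi$.
\end{proposition}
\begin{proof}
This is the argument of \cite[Proposition 8.1]{GKRV}, with the outer circles left unglued. By (F1), $\mc U^{\otimes m}\mc A_\Sigma$ is the orthonormalisation of $Z_\Sigma$. By (F3), tensor powers of $\mc U$ commute with the contraction of two Hilbert--Schmidt tensors along any set of circles. If the graph has no loop, we add the pants one at a time and obtain the formula for almost every $a$.

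A loop is a one-holed torus, and it suffices to treat this surface. Test its outer circle against $\mc U^t\psi$, where $\psi$ has compact support and finite level. By (F2), we must compute the trace of a trace class operator $A$, which equals the trace of $\mc UA\mc U^*$. By (F5), the kernel of this operator is continuous at each level. Its compression to $|\xi|\leq R$ and to levels at most $R$ therefore has trace equal to the integral of the diagonal \cite{Br}. As $R\to\infty$, the compressions converge in trace norm, and the integrals converge by Proposition \ref{prop:bound}.

Both sides of the formula are continuous in $a$, so it holds everywhere.
\end{proof}

\section{Deformation of contours and the proof of the conformal bootstrap}\label{sec:contours}

We first continue the bootstrap integral one variable at a time. Then we identify the continuation with the probabilistic correlation function, and with the sum over active sets.

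\subsection{Integration in one variable}
\begin{definition}
A meromorphic function $f(a,x)$ on $\C^m\times\C^L$ is \emph{tame} if there is a family of real affine forms $\la$ with the following properties.
\begin{enumerate}
\item The forms have finitely many linear parts, $\la(0)>0$, and for each $C$ only finitely many forms satisfy $\la(0)\leq C$.
\item For each $T$ there are a finite product $\Pi$ of these forms and $\delta>0$ such that $\Pi f$ is holomorphic and $O(e^{-\delta|\Im x|^2})$ on $\{|a|<T,\ |\Re x|<T\}$.
\end{enumerate}
A series of tame functions converges \emph{normally} if the same $\Pi$ and $\delta$ serve for all its terms, with summable constants.
\end{definition}

By Proposition \ref{prop:bound}, $\sum I_\bn$ and $\sum J_\bn$ are normally convergent series of tame functions. Let $f$ be tame, let $u$ be one of the variables $x_e$, and let $z'$ denote the remaining variables. A pole that depends on $u$ is a graph $u=\phi(z')$. We call it a \emph{left} pole if $\phi(0)<0$, and a \emph{right} pole if $\phi(0)>0$.

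\begin{lemma}\label{lem:one}
The function $F(z')=\int_\R f(z',i\xi)\,\dd\xi$, defined for small $\Re z'$, extends to a tame function, and this operation preserves normal convergence. The poles of $F$ lie among the poles of $f$ that do not depend on $u$, and the hyperplanes where a left pole meets a right pole. Away from these, if no pole lies on the line $\Re u=\sigma$,
\begin{equation}\label{one}
F(z')=\int_\R f(z',\sigma+i\xi)\,\dd\xi+2\pi\sum_{\substack{\phi\text{ \rm left}\\ \Re\phi>\sigma}}\Res_{u=\phi}f-2\pi\sum_{\substack{\phi\text{ \rm right}\\ \Re\phi<\sigma}}\Res_{u=\phi}f .
\end{equation}
\end{lemma}
\begin{proof}
Fix $T$. There are finitely many linear parts, so we can choose $X$ such that $|\Re\phi(z')-\phi(0)|\leq X-1$ for all poles, on the region of size $T$. Take the product $\Pi$ for the size $T+X+1$ and write it as $\Pi_0\Pi_-\Pi_+$. Here $\Pi_0$ does not depend on $u$, and $\Pi_-$, $\Pi_+$ are the monic polynomials in $u$ made of the left and of the right poles.

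Up to sign, their resultant is $\mc R=\prod(\phi_+-\phi_-)$, a product of forms that are positive at the origin. There are polynomials $A,B$ with $\mc R=A\Pi_++B\Pi_-$. With $h=\Pi f$, this gives $\mc R\Pi_0f=Ah/\Pi_-+Bh/\Pi_+$. For small $\Re z'$ we can move the contour to the right in the first term and to the left in the second:
\[\mc R\,\Pi_0F(z')=\int_\R\frac{Ah}{\Pi_-}(z',X+i\xi)\,\dd\xi+\int_\R\frac{Bh}{\Pi_+}(z',-X+i\xi)\,\dd\xi .\]
Both denominators have modulus at least $1$ on the whole region of size $T$. The right-hand side is therefore holomorphic there, with a Gaussian bound proportional to that of $h$. Moving both lines to $\Re u=\sigma$ gives \eqref{one}.
\end{proof}

Iterating the lemma in Proposition \ref{prop:spec}, and using \eqref{J}, we obtain the following.

\begin{corollary}\label{cor:Y}
The functions $Z_\Sigma$ and $Y_\Sigma:=Z_\Sigma/\prod_i\hat\mu^{a_i/\gamma}\Upsilon(a_i)$ extend to tame functions on $\C^m$, and $Y_\Sigma$ is even in each $a_i$. In every decomposition, they are the continuations of the integrals of $I$ and $J$.
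\end{corollary}

\subsection{Identification with the path integral}\label{sub:ident}
Remove disjoint analytic discs around the marked points of a closed surface, and call $\Sigma$ what remains. Take empty diagrams. By (F1) and (F4), the integral \eqref{Z} is holomorphic in the tube $\{\Re a_i>0,\ \sum\Re a_i<NQ\}$ and continuous up to $i\R^m$. On $i\R^m$ it agrees with the tame function of Corollary \ref{cor:Y}, which is holomorphic near $i\R^m$. By Schwarz reflection in each variable in turn, the two agree in the tube.

For real $a$ in the tube, glue the discs back using (F2), (F4) and Weyl covariance. This gives
\begin{equation}\label{GZ}
G(a)=\kappa\, e^{\sum c_i\Delta(a_i)}Z_\Sigma(a)\qquad\text{throughout \eqref{seiberg}}.
\end{equation}
The same argument, applied to a single building block, identifies its amplitude with the continuation of (F5) with empty diagrams at its marked points. So, once the prefactor in \eqref{GZ} is included, $I$ is the integrand of \eqref{old}. Thus $G$ is the meromorphic continuation to $\C^m$ of $\int I(a,i\xi)\,\dd\xi$.

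\subsection{Proof of Theorem \ref{th:main}}
Fix $T$ and let $|a|<T$, $|\eta|<1$, where $\eta$ may now be complex. We write $\la_j^\eta=\la_j+\eta_j$.

\emph{Finiteness.} There is $B>0$ with $-\Re(\beta_j+\eta_j)\leq B$ for all $j$. Suppose that $\Re t_j\geq0$ for all $j\in S$, and put $\sigma=\Re x_S$. Then
\[|\sigma|^2=\sum_{j\in S}\Re t_j\ \ell_j\cdot\sigma=-\sum_{j\in S}\Re t_j\,\Re(\beta_j+\eta_j)\leq B\sum_{j\in S}\Re t_j\leq CB|\sigma|,\]
because the $\ell_j$ range over a finite set. Hence $|\sigma|\leq CB$. The same identity shows that only $\emptyset$ is active when all $\Re(\beta_j+\eta_j)$ are positive.

Let $\mc J$ be a finite set containing every $j$ for which $\Re\la_j\leq1$ somewhere in $\{|a|<T,\ |\Re x|\leq CB+1\}$. All the sets $S$ just considered are contained in $\mc J$, which completes the proof of (1). The function $I\prod_{j\in\mc J}\la_j$ is holomorphic in this region and has Gaussian decay.

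The perturbed integrand is tame, with parameters $(a,\eta)$. Let $G(a,\eta)$ be the continuation of its integral. Its polar hyperplanes avoid the origin, so none of them contains $\{\eta=0\}$, and $G(a,0)=G(a)$.

\emph{Crossing a wall.} For $S\subset\mc J$ with independent vectors, consider the $|\mc J|$ affine functions of $(a,\eta)$
\begin{equation}\label{walls}
t_j\quad(j\in S),\qquad\la^\eta_j(a,x_S)\quad(j\in\mc J\setminus S).
\end{equation}
They have real coefficients, and their linear parts in $\eta$ are independent. As $S$ varies, the zero sets of their real parts are walls that cut the parameter domain into finitely many chambers. In each chamber $\Phi=\sum_{S\text{ active}}\mc I_S^\eta$ is holomorphic. In a chamber adjacent to the origin, $\Phi=\mc I_\emptyset^\eta=G(a,\eta)$. We claim that $\Phi$ continues meromorphically across every wall.

Take a point lying on exactly one wall. For each $S$, at most one of the functions \eqref{walls} has vanishing real part there. Let $S$ be active at this point. If no real part vanishes, $\mc I^\eta_S$ is holomorphic across the wall. Otherwise $\Re\la^\eta_j(a,x_S)=0$ for a single $j\notin S$. Let $\ell_j^\perp$ be the projection of $\ell_j$ on $S^\perp$. If $\ell_j^\perp=0$, then $\la^\eta_j$ is constant on the contour, and $\mc I^\eta_S$ is meromorphic across the wall.

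If $\ell_j^\perp\neq0$, put $S'=S\cup\{j\}$. Then
\[x_{S'}=x_S+t_j\ell_j^\perp,\qquad t_j=-\frac{\la^\eta_j(a,x_S)}{|\ell_j^\perp|^2},\]
and the Gram determinant of $S'$ is $|\ell_j^\perp|^2$ times that of $S$. So $S'$ is active exactly on the side where $\Re\la^\eta_j(a,x_S)<0$. Apply the residue theorem in the direction $\ell_j^\perp$. It shows that the continuation of $\mc I^\eta_S$ from the other side is $\mc I^\eta_S+\mc I^\eta_{S'}$.

Conversely, a set $S'$ that becomes active or inactive at the wall has exactly one $j$ with $\Re t_j=0$. It therefore arises in this way from $S'\setminus\{j\}$. This proves the claim, and so $\Phi=G(a,\eta)$ in every chamber.

\emph{Conclusion.} For fixed $a$, the real $\eta$ lying on a wall form finitely many hyperplanes. For $a$ outside a locally finite union of hyperplanes, $G(a,\eta)$ is holomorphic at $(a,0)$. This proves (3).

Now let $a$ be non-resonant, and suppose $\Re t_j\geq0$ for all $j\in S$. The subset $S_0=\{j\in S:\Re t_j>0\}$ is active and $\Re x_{S_0}=\Re x_S$, so non-resonance forces $S_0=S$. The list of active sets is therefore constant near $(a,0)$, and each $\mc I^\eta_S$ is holomorphic there. This proves (2).\qed

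\section{Poles of the correlation functions}\label{sec:poles}

In this section we prove Theorem \ref{th:poles}. By \eqref{shift}, \eqref{GZ} and the evenness of $Y_\Sigma$, formula \eqref{factor} follows from the next proposition.

\begin{proposition}\label{prop:Y}
Let $\Sigma$ have type $(\bg,m)$. The external diagrams are arbitrary if $m\geq2$, and empty if $m=1$. Then $Y_\Sigma$ is an entire function times
\[\prod_{i=1}^m\Gamma_b(Q+a_i)\Gamma_b(Q-a_i)\prod_{\eps\in\{\pm1\}^m}\Gamma_b\Big(\frac{NQ+\eps\cdot a}2\Big).\]
\end{proposition}

Since $Y_\Sigma$ is tame, it suffices to bound the order of its pole along each hyperplane.

\subsection{Pinched contours}
In the setting of Lemma \ref{lem:one}, let $H$ be a hyperplane in the space of $z'$. A point $z^0\in H$ is \emph{generic} if it lies on no other hyperplane where a form independent of $u$ vanishes or where two poles meet. We call $u_0$ a \emph{pinch} if a left pole and a right pole both pass through $(z^0,u_0)$. Its \emph{multiplicity} is the sum of the orders of all left and right poles through this point, minus one.

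\begin{lemma}\label{lem:pinch}
Suppose that $f$ has a pole of order at most $d_0\geq0$ along $H\times\C$. On a line through $z^0$ transverse to $H$, the order of the pole of $F$ at $z^0$ is at most $d_0+d_1$. Here $d_1$ is the largest multiplicity of a pinch, and $d_1=0$ if there is none. If $f$ is multiplied by a polynomial in $u$ vanishing at a pinch to an order at least its multiplicity, that pinch can be disregarded.
\end{lemma}
\begin{proof}
Let $\zeta$ be a coordinate on the line, vanishing at $z^0$. Use \eqref{one} with a line $\Re u=\sigma$ free of poles at $\zeta=0$. The integral is $O(\zeta^{-d_0})$. Group the residues according to the limit $u_0$ of the pole as $\zeta\to0$.

If $u_0$ is not a pinch, either all the poles tending to $u_0$ occur in \eqref{one} or none does. Their residues then add up to an integral over a fixed circle, which is $O(\zeta^{-d_0})$. Near a pinch,
\[\zeta^{d_0}f=h(\zeta,u)\prod_j(u-u_0-c_j\zeta)^{-o_j},\]
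with $h$ holomorphic and the $c_j$ distinct. The substitution $u=u_0+\zeta u'$ shows that each residue of this function is $O(\zeta^{1-\sum o_j})$. A factor $(u-u_0)^M$ improves this by $\zeta^M$.
\end{proof}

Cut $\Sigma$ along one curve, with variable $x$, and let $\Sigma^{\rm cut}$ be the result. Complete this curve to a decomposition, and integrate $J$ over all the other edges. We obtain $Y_\Sigma(a)=\int W(a,i\xi)\,\dd\xi$, in the sense of Lemma \ref{lem:one}, with
\begin{equation}\label{W}
W(a,x)=\kappa\sum_{n,\tilde n}\Upsilon(x)\Upsilon(-x)\,\big\langle F_n^{-1}(x)\otimes F_{\tilde n}^{-1}(x),\ Y_{\Sigma^{\rm cut}}(a,x,x)\big\rangle .
\end{equation}
The bracket contracts the diagrams on the two new circles. If the curve separates $\Sigma$ into $\Sigma'$ and $\Sigma''$, then $Y_{\Sigma^{\rm cut}}=Y_{\Sigma'}Y_{\Sigma''}$. The series converges normally, and its coefficients $\Upsilon(x)\Upsilon(-x)F_n^{-1}\otimes F_{\tilde n}^{-1}$ are entire by Lemma \ref{lem:kac}. Hence any bound on the poles of $Y_{\Sigma^{\rm cut}}$ that holds for all diagrams also holds for $W$.

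\subsection{Proof of Proposition \ref{prop:Y} for $m\geq2$}
We argue by induction on $N$. For a pair of pants, (F5) and \eqref{dozz} give the claim, and there is no pole of the form $a_i=\text{const}$.

Let $N\geq2$, and cut $\Sigma$ into $\Sigma'$ and $\Sigma''$, with external variables $a'$ and $a''$ and with $N'+N''=N$. By the induction hypothesis, the poles of $W$ are among the following.
\begin{enumerate}
\item[(i)] Left poles $x=\eps\cdot a'-N'Q-2k$ and right poles $x=\eps\cdot a'+N'Q+2k$, of order at most $\omega(k)$, and likewise for $\Sigma''$.
\item[(ii)] Poles $x=\text{const}$.
\item[(iii)] Poles $a_i=\text{const}$, where $i$ belongs to a side that is not a pair of pants.
\end{enumerate}
A side with no external variable contributes a tame function of $x$ alone, and hence only poles of type (ii).

The \emph{support} of a hyperplane $H\subset\C^m$ is the set of variables that occur in its equation. By Lemma \ref{lem:one}, the support of a pole of $Y_\Sigma$ is either contained in one side of the cut, or consists of all the variables. We now choose the cut according to $H$.

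\smallskip
\noindent\textbf{Case 1: the support has at least $2$ and fewer than $m$ elements.} Let $\Sigma'$ be a pair of pants carrying one variable from the support and one from outside it. The support is then contained in neither side, so $H$ is not a pole.

\smallskip
\noindent\textbf{Case 2: $H=\{a_i=a^*\}$.} By evenness we may assume $a^*>0$. Let $\Sigma'$ be a pair of pants carrying $a_i$ and some $a_j$. Then $d_0=0$. At a generic point of $H$, a pinch can only involve poles of $\Sigma'$ with the same sign of $a_j$. After translating $x$ by $\pm a_j$, the left poles are at $\pm a_i-Q-2k$ and the right poles are at $\pm a_i+Q+2k'$.

Since $a^*>0$, the only possible meeting is $a^*-Q-2k=-a^*+Q+2k'$, and no third pole passes through that point. Thus $a^*=Q+k+k'$. By Lemma \ref{lem:pinch} and \eqref{sumset}, the order of the pole is at most $\omega(a^*-Q)$, as required.

\smallskip
\noindent\textbf{Case 3: full support, and $(\bg,m)\neq(1,2)$.} We can cut so that both sides carry external variables. If $m\geq3$, take for $\Sigma'$ a pair of pants. If $m=2$ and $\bg\geq2$, take sides of types $(1,2)$ and $(\bg-1,2)$. Again $d_0=0$.

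At a generic point of $H$, a pinch involves exactly one pole of type (i) from each side and no other pole. Indeed, any further coincidence would put the point on a hyperplane supported in one side. So $H=\{\eps\cdot a=NQ+2K\}$ with $K=k+k'$. The order of the pole is at most $\omega(K)$, by \eqref{sumset}.

\smallskip
\noindent\textbf{Case 4: full support, and $(\bg,m)=(1,2)$.} The type $(0,4)$ is already settled by Cases 1--3. Cut $\Sigma$ into two pairs of pants, carrying $(a_1,x_1,x_2)$ and $(a_2,x_1,x_2)$. With $x_\pm=x_1\pm x_2$, the integrand $J$ is an entire function times $\Theta(a,x_+)\Theta(a,x_-)$, where
\[\Theta(a,u)=\prod_{i=1,2}\ \prod_{\eps,\eps'=\pm1}\Gamma_b\Big(\frac{Q+\eps a_i+\eps'u}2\Big).\]
Integrating in $x_-$ and then in $x_+$ shows that $H$ can be a pole only if $H=\{\eps\cdot a=2Q+2K\}$ with $K\in\Lambda$. By evenness we take $H=\{a_1+a_2=2Q+2K\}$, and we put $d=\omega(K)$. Fix a generic $a^0\in H$ with $\Im a^0_1\neq0$, and a transverse line through it.

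Each of the two integrations has its pinches in the set
\[U=\{\pm(a_1^0-Q-2k):\ k\in\Lambda,\ K-k\in\Lambda\},\]
with multiplicity at most $d$. This only bounds the order of the pole by $2d$. To reach $d$ we split the integrand into three parts, using two observations.

\emph{(a) Let $\pi(u)=\prod_{u_0\in U}(u-u_0)^d$. For any polynomial $A(x_1,x_2)$, the integral of $\pi(x_\pm)AJ$ has a pole of order at most $d$ at $a^0$.} Indeed, integrate first in $x_\mp$. This creates poles that do not depend on $x_\pm$, of order at most $d$ along $H$. In the second integration, $\pi$ removes all the pinches.

\emph{(b) There are a finite set $X\subset\R$ and an integer $M$ with the following property. If a polynomial $\chi$ vanishes to order $M$ on $X$, then the integrals of $\chi(x_1)J$ and $\chi(x_2)J$ have poles of order at most $d$ at $a^0$.} By symmetry it suffices to consider $\chi(x_1)J$. Integrate first in $x_2$, which gives the function $W(a,x_1)$ of \eqref{W}. At a generic point of $H\times\C$, each pinch in $x_2$ involves exactly one pole from each pair of pants. So $W$ has a pole of order at most $d$ along $H\times\C$.

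Now $\Sigma^{\rm cut}$ has type $(0,4)$. The poles of $W$ that depend on $x_1$ are therefore of the form $x_1=c$ or $2x_1=\pm a_1\pm a_2+c$, with $c$ real. At $a^0$ they are all real, except those with linear part $\pm(a_1-a_2)/2$. Two of the latter are either parallel or have opposite non-zero imaginary parts, so they do not meet. Hence all the pinches in $x_1$ are real, and Lemma \ref{lem:pinch} proves (b).

At each point with $(x_+,x_-)\in U^2$, exactly one of $x_1,x_2$ is real. Take $M\geq2d$, and choose $\chi$ by Hermite interpolation as follows. It vanishes to order $M$ on $X$ and at the real coordinates of these points, and $\chi-1$ vanishes to order $M$ at their non-real coordinates. Then $\theta=1-\chi(x_1)-\chi(x_2)$ vanishes to order $2d$ at all of these points. By the Chinese remainder theorem, $\theta$ lies in the ideal generated by $\pi(x_+)$ and $\pi(x_-)$. Write
\[J=\chi(x_1)J+\chi(x_2)J+\theta J.\]
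By (a) and (b), $Y_\Sigma$ has a pole of order at most $d$ at $a^0$. Since $a^0$ is generic, the same holds along $H$.\qed

\subsection{Fusion and one-point functions}
From now on the external diagrams are empty, and we write $[a]=\sum_ia_i$. We need the residue at the Seiberg bound. The Girsanov transform and the integration over the zero mode give (see \cite{DKRV,DRV} and \cite[Section 4]{GRV})
\[G(a)=\gamma^{-1}\mu^{-s_0/\gamma}\,\Gamma(s_0/\gamma)\,e^{\mathfrak q(a)}\,\mathbb E\big[M_a^{-s_0/\gamma}\big],\qquad s_0=NQ-[a].\]
Here $\mathfrak q$ is a quadratic polynomial, and $M_a$ is the total mass of a multiplicative chaos with logarithmic singularities at the marked points. For $a$ in a compact subset of $(0,\infty)^m$, $M_a$ is bounded above by a finite random variable, and below by one having all negative moments. So the expectation tends to $1$ as $s_0\downarrow0$. By \eqref{GZ} and analytic continuation, for $m\geq2$,
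\begin{equation}\label{seibres}
\text{$Z_\Sigma$ has a simple pole along $[a]=NQ$, with entire and nowhere vanishing residue.}
\end{equation}

Insert a flat cylinder of length $t\geq0$ along a cutting curve, and call $\Sigma_t$ the result. By (F5),
\begin{equation}\label{cyl}
Z_{\Sigma_t}(a)=\kappa_t\int_\R\sum_{n,\tilde n}e^{t(x^2/2-n-\tilde n)}W_{n,\tilde n}(a,x)\Big|_{x=i\xi}\dd\xi ,
\end{equation}
in the sense of Lemma \ref{lem:one}. The functions $W_{n,\tilde n}$ are the terms of \eqref{W} multiplied by $\prod_i\hat\mu^{a_i/\gamma}\Upsilon(a_i)$. They are even in $x$ and independent of $t$. Up to a factor $\kappa$, $W_{0,0}=Z_{\Sigma^{\rm cut}}(a,-x,x)$.

\begin{lemma}\label{lem:fusion}
Suppose that the curve separates $\Sigma$ into $\Sigma'$ and $\Sigma''$, and that $a'$ is not empty. Let $s^*>0$ and $d\geq0$. If every $Z_{\Sigma_t}$ has a pole of order at most $d$ along $H=\{[a']+[a'']=s^*+N'Q\}$, then $Z_{\Sigma''}(x,a'')$ has a pole of order at most $d$ along $x+[a'']=s^*$.
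\end{lemma}
\begin{proof}
Put $x(a)=[a']-N'Q$. Choose a generic $a^0\in H$ with positive entries, taking $a''$ so small that $x^*:=x(a^0)>0$ and that no pole coming from $\Sigma''$ has reached $i\R$. Add $\zeta$ to the first entry of $a'$, with $|\zeta|=r$ small. We apply \eqref{one} to \eqref{cyl}, with a small generic $\sigma\in(0,x^*)$.

The residues are taken at poles of type (i) coming from $\Sigma'$. Two of them are the simple poles $\pm x(a)$, which contribute equally. At $\zeta=0$, all the others are real and of modulus less than $x^*$. So, for $r$ small, $\Re x^2$ stays below $\Re x(a)^2$ by a fixed amount, both at these other poles and on the line $\Re x=\sigma$. The terms with $n+\tilde n\geq1$ carry a further factor $e^{-t}$. Hence, uniformly on $|\zeta|=r$,
\[\lim_{t\to\infty}\kappa_t^{-1}e^{-tx(a)^2/2}Z_{\Sigma_t}(a)=\varphi(a')\,Z_{\Sigma''}(x^*+\zeta,a''),\]
where $\varphi$ is entire and nowhere zero by \eqref{seibres}.

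The possible polar hyperplanes do not depend on $t$. So, for $r$ small, the left-hand side times $\zeta^d$ is holomorphic in $|\zeta|\leq r$ for every $t$. The same then holds for the limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Y} for $m=1$]
Apply Lemma \ref{lem:fusion} with $\Sigma''$ the given surface and $\Sigma'$ a pair of pants. The surfaces $\Sigma_t$ have type $(\bg,2)$, which is already treated. We find that the pole of $Z_{\Sigma''}$ at any $s^*>0$ has order at most that of $\Gamma_b((NQ-a)/2)$. Dividing by $\Upsilon(a)$ adds at most the order of the pole of $\Gamma_b(Q-a)$ at $s^*$. The function $Y_{\Sigma''}$ is even and tame, so its poles are real, non-zero and symmetric. This covers all of them.
\end{proof}

\subsection{The poles are attained}
It remains to prove the last assertion of Theorem \ref{th:poles}. Fix $K\in\Lambda$, and put $d=\omega(K)$ and $H=\{[a]=NQ+2K\}$. Any surface with boundary can be closed by gluing discs, so by \eqref{GZ} we may work with $Z_\Sigma$.

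For the type $(0,3)$ the assertion follows from \eqref{dozz}. For any other type with $m\geq3$, apply Lemma \ref{lem:fusion} with $\Sigma''$ a pair of pants and $\Sigma'$ of type $(\bg,m-1)$. For $m\leq2$ and $\bg\geq2$, apply it with $\Sigma''$ of type $(1,m)$ and $\Sigma'$ of type $(\bg-1,2)$. This leaves the types $(1,1)$ and $(1,2)$.

For these we use \eqref{cyl} along a non-separating curve. Each $W_{n,\tilde n}$ has a pole of order at most $d$ along $H\times\C$, and the surface can be chosen so that $W_{0,0}$ has order exactly $d$. Let us check this in the two cases.

If $m=1$ and $b^2\notin\Q$, then $d=1$. In \eqref{dozz}, the double pole of $\Gamma_b((Q-a)/2)^2$ meets a simple zero of $\Upsilon(a)$, which gives the claim.

If $m=2$, the upper bound was obtained in Case 4(b). Take for $\Sigma^{\rm cut}$ two pairs of pants joined by a cylinder of length $t'$. For generic real $x>0$ and $a_1>Q+2K$, the pinches on this cylinder are at $\pm(a_1\pm x-Q-2k)$, with $k,K-k\in\Lambda$. At the outermost ones, $\pm(a_1+x-Q)$, a simple pole meets a pole of order exactly $d$. As in Lemma \ref{lem:fusion}, these two pinches contribute equally and dominate the Laurent coefficient of order $d$ as $t'\to\infty$. This coefficient is therefore non-zero for large $t'$.

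Now fix a generic real $a^0\in H$ and add $\zeta$ to its last entry. The coefficient of $\zeta^{-d}$ in $W_{0,0}$ is a non-zero even meromorphic function $w(x)$ with real poles. So $w(x)\sim cx^{2j}$ at $0$, with $c\neq0$ and $j\in\Z$. Apply \eqref{one} to \eqref{cyl} with a small $\sigma>0$, and extract the coefficient of $\zeta^{-d}$ in $Z_{\Sigma_t}/\kappa_t$.

Up to an exponentially small error, the residues contribute a finite linear combination of functions $t^ne^{\beta t}$ with $n\in\N$ and $\beta\geq0$. The line integral contributes
\[\int_\R e^{tx^2/2}w(x)\Big|_{x=\sigma+i\xi}\dd\xi+O(e^{-t/2})\ \sim\ c\,c_j\,t^{-j-1/2},\qquad c_j=\int_\R e^{x^2/2}x^{2j}\Big|_{x=1+i\xi}\dd\xi ,\]
as one sees by moving the line to $\Re x=t^{-1/2}$ and rescaling. We have $c_0=\sqrt{2\pi}$ and $c_{j+1}=-(2j+1)c_j$, so $c_j\neq0$. A half-integer power of $t$ cannot be cancelled by the residue terms. Hence the coefficient of $\zeta^{-d}$ is non-zero for large $t$. This completes the proof of Theorem \ref{th:poles}.\qed

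\begin{thebibliography}{BGKRX26}

\bibitem[ABT22]{ABT} P.~Arnaudo, G.~Bonelli and A.~Tanzini. On the convergence of Nekrasov functions. arXiv:2212.06741.

\bibitem[BGKRV24]{BGKRV} G.~Baverez, C.~Guillarmou, A.~Kupiainen, R.~Rhodes and V.~Vargas. The Virasoro structure and the scattering matrix for Liouville conformal field theory. \emph{Probab. Math. Phys.}, 5(2):269--320, 2024.

\bibitem[BGKRX26]{BGKRX} G.~Baverez, C.~Guillarmou, A.~Kupiainen, R.~Rhodes and Y.~Xie. Virasoro conformal blocks and modular functor from Liouville CFT. arXiv:2610.03540.

\bibitem[BPZ84]{BPZ} A.~A. Belavin, A.~M. Polyakov and A.~B. Zamolodchikov. Infinite conformal symmetry in two-dimensional quantum field theory. \emph{Nuclear Phys. B}, 241:333--380, 1984.

\bibitem[Bri88]{Br} C.~Brislawn. Kernels of trace class operators. \emph{Proc. Amer. Math. Soc.}, 104:1181--1190, 1988.

\bibitem[BW18]{BW} G.~Baverez and M.~D. Wong. Fusion asymptotics for Liouville correlation functions. arXiv:1807.10207.

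\bibitem[CEMR25]{CEMR} S.~Collier, L.~Eberhardt, B.~M\"uhlmann and V.~A. Rodriguez. The complex Liouville string: the worldsheet. \emph{SciPost Phys.}, 19:033, 2025.

\bibitem[DKRV16]{DKRV} F.~David, A.~Kupiainen, R.~Rhodes and V.~Vargas. Liouville quantum gravity on the Riemann sphere. \emph{Comm. Math. Phys.}, 342:869--907, 2016.

\bibitem[DO94]{DO} H.~Dorn and H.-J. Otto. Two- and three-point functions in Liouville theory. \emph{Nuclear Phys. B}, 429:375--388, 1994.

\bibitem[DRV16]{DRV} F.~David, R.~Rhodes and V.~Vargas. Liouville quantum gravity on complex tori. \emph{J. Math. Phys.}, 57:022302, 2016.

\bibitem[GKRV21]{GKRV} C.~Guillarmou, A.~Kupiainen, R.~Rhodes and V.~Vargas. Segal's axioms and bootstrap for Liouville Theory. arXiv:2112.14859.

\bibitem[GKRV24]{GKRV1} C.~Guillarmou, A.~Kupiainen, R.~Rhodes and V.~Vargas. Conformal bootstrap in Liouville Theory. \emph{Acta Math.}, 233:33--194, 2024.

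\bibitem[GL91]{GL} M.~Goulian and M.~Li. Correlation functions in Liouville theory. \emph{Phys. Rev. Lett.}, 66:2051--2055, 1991.

\bibitem[GRSS23]{GRSS2} P.~Ghosal, G.~Remy, X.~Sun and Y.~Sun. Analyticity and symmetry of Virasoro conformal blocks via Liouville CFT. Preprint, 2023, as cited in \cite{GKRV}.

\bibitem[GRSS24]{GRSS} P.~Ghosal, G.~Remy, X.~Sun and Y.~Sun. Probabilistic conformal blocks for Liouville CFT on the torus. \emph{Duke Math. J.}, 173:1085--1175, 2024.

\bibitem[GRV19]{GRV} C.~Guillarmou, R.~Rhodes and V.~Vargas. Polyakov's formulation of $2d$ bosonic string theory. \emph{Publ. Math. IH\'ES}, 130:111--185, 2019.

\bibitem[GRW26]{GRW} C.~Guillarmou, R.~Rhodes and B.~Wu. Conformal bootstrap for surfaces with boundary in Liouville CFT. Part II: spectral resolution and bootstrap. arXiv:2610.03539.

\bibitem[HO97]{HO} G.~J. Heckman and E.~M. Opdam. Yang's system of particles and Hecke algebras. \emph{Ann. of Math.}, 145:139--173, 1997.

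\bibitem[KR87]{KR} V.~G. Kac and A.~K. Raina. \emph{Bombay Lectures on Highest Weight Representations of Infinite Dimensional Lie Algebras}. World Scientific, 1987.

\bibitem[KRV20]{KRV} A.~Kupiainen, R.~Rhodes and V.~Vargas. Integrability of Liouville theory: proof of the DOZZ formula. \emph{Ann. of Math.}, 191:81--166, 2020.

\bibitem[LF26]{LF} B.~Le Floch. Convergence of Nekrasov instanton sum with adjoint matter, arXiv:2602.19425, and Convergence of Nekrasov instanton sum for unitary quivers, arXiv:2606.31953.

\bibitem[Tes01]{Te} J.~Teschner. Liouville theory revisited. \emph{Classical Quantum Gravity}, 18:R153--R222, 2001.

\bibitem[ZZ96]{ZZ} A.~Zamolodchikov and Al.~Zamolodchikov. Conformal bootstrap in Liouville field theory. \emph{Nuclear Phys. B}, 477:577--605, 1996.

\end{thebibliography}

\end{document}
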